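\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}

\title[Universality of Internal Aggregation]{Universality of Internal Aggregation on Graphs of Bounded Degree via the Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that internal DLA, rotor-router aggregation, and the divisible sandpile agree up to a bounded displacement of almost all of their mass, on every infinite connected graph of bounded degree and for every finite initial configuration. The three models therefore have the same scaling limits as measures. We also determine exactly when internal DLA has a limit shape in the stronger sense of symmetric difference, and we show that it has none on the lamplighter graph.
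\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

Internal aggregation is a way of spreading a pile of particles over a graph until no vertex holds more than one. In \emph{internal diffusion limited aggregation} (IDLA), each particle in turn performs a simple random walk and settles at the first vacant vertex that it finds \cite{DF}. In \emph{rotor-router aggregation} the random steps are replaced by a deterministic rule: each vertex sends successive particles to its neighbors in cyclic order. In the \emph{divisible sandpile} the mass is continuous, and a vertex holding more than one unit shares the excess equally among its neighbors. The last model is the easiest to understand, because its final state is given by an obstacle problem.

Lawler, Bramson, and Griffeath proved that the IDLA cluster of a point source in a Euclidean lattice is asymptotically a ball \cite{LBG}. Levine and Peres proved the same for the other two models \cite{LP1}, and then showed that on Euclidean lattices all three have a common scaling limit for general initial densities \cite{LP2}. This agreement is expected to have nothing to do with the lattice. The expectation that it holds on other graphs is a folklore conjecture known as \emph{limit shape universality}; see \cite{HSH,CK} for discussion, and \cite{LP3} for a survey of the models.

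The published results on other graphs treat particular geometries. They include the comb \cite{HS}, supercritical percolation clusters \cite{DLYY}, the Sierpi\'nski gasket \cite{CHST,HSH,CK}, and mated-CRT maps \cite{BG}. For groups of exponential growth \cite{BB} and for nonamenable graphs \cite{H}, the IDLA cluster of a point source has been compared with level sets of the Green's function. These arguments rest on information about random walk or volume growth on the graph at hand.

In this paper we compare the three models using only a bound on the degree. Some care is needed in saying what it means for two clusters to agree, since we will see that their symmetric difference need not be small even on an amenable Cayley graph. We measure instead how far the mass of one must be moved to produce the other. For $R\ge1$ and a summable function $\xi$ on the vertex set $V$, let
\begin{equation}\label{eq:norm}
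\|\xi\|_R:=\sup\Big\{\Big|\sum_x f(x)\xi(x)\Big| \;:\; 0\le f\le1,\ |f(x)-f(y)|\le\tfrac1R\text{ for }x\sim y\Big\}.
\end{equation}
If $\alpha$ and $\beta$ are measures of equal mass, then by Kantorovich duality $\|\alpha-\beta\|_R$ is the least cost of transporting $\alpha$ to $\beta$ when a move from $x$ to $y$ costs $\min\{\dist(x,y)/R,1\}$. In particular, if $\|\alpha-\beta\|_R\le\epsilon n$, then $\alpha$ can be carried to $\beta$ with all but $\epsilon n$ of the mass moving a distance less than $R$.

The following is our main result.

\begin{theo}[Universality on Graphs of Bounded Degree]\label{Main}
For every $d\ge2$ and $\epsilon>0$ there is an $R=R(d,\epsilon)$ with the following property. Place $n\ge1$ particles in any way on any infinite connected graph with degrees at most $d$. Let $A$ be the IDLA cluster, let $Q$ be the rotor-router cluster for any choice of rotors, and let $\mu$ be the final state of the divisible sandpile. Then
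\begin{itemize}
\item[(A)] $\E\|\one_A-\mu\|_R\le\epsilon n$,
\item[(B)] $\Pp\big(\|\one_A-\mu\|_R>2\epsilon n\big)\le e^{-2\epsilon^2n}$, and
\item[(C)] $\one_Q$ can be transported to $\mu$ with average displacement at most $3d$. In particular, $\|\one_Q-\mu\|_r\le 3dn/r$ for every $r\ge1$.
\end{itemize}
\end{theo}

\noindent
Since $R$ does not depend on the graph or on the number of particles, the displacement disappears under any rescaling.

\begin{coro}[Common Scaling Limits]\label{Scaling}
Let $G_k$ be infinite connected graphs with degrees at most $d$, carrying $n_k\ge1$ particles. Let $\iota_k$ map the vertices of $G_k$ into a separable metric space so that the images of neighbors are at distance at most $\delta_k$, where $\delta_k\to0$. Push forward $\one_A/n_k$, $\one_Q/n_k$, and $\mu/n_k$ by $\iota_k$. Then the bounded Lipschitz distances between these three probability measures tend to zero in probability. Thus if any one of them converges weakly to a measure (in probability, in the case of IDLA), so do the other two, with the same limit.
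\end{coro}

This proves limit shape universality for the three models on all graphs of bounded degree, when shapes are understood as measures. We make no assertion about the Hausdorff distance between the clusters, which is what is controlled in several of the papers cited above, or about the Abelian sandpile.

For a single source one can ask for more, namely that the cluster differ from a deterministic set in $o(n)$ vertices. We show that the obstacle problem decides when this happens. Write $A_n$, $Q_n$, and $\mu_n$ for the three models started from $n$ particles at a vertex $o$. Write $D_n$ for the set of vertices which emit mass in the divisible sandpile, and $\partial D_n$ for its outer vertex boundary.

\begin{theo}[Criterion for a Limit Shape]\label{Criterion}
On an infinite connected graph of bounded degree, the following are equivalent.
\begin{itemize}
\item[(A)] There are deterministic sets $S_n$ with $|A_n\triangle S_n|/n\to0$ in probability.
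\item[(B)] $|\partial D_n|=o(n)$.
\item[(C)] $\|\mu_n-\one_{D_n}\|_{\ell^1}=o(n)$, almost surely $|A_n\triangle D_n|=o(n)$, and $|Q_n\triangle D_n|=o(n)$ uniformly in the choice of rotors.
\end{itemize}
\end{theo}

\noindent
Condition (B) says that the $D_n$ are F\o lner sets. Neither amenability nor the Liouville property guarantees this.

\begin{theo}[Groups without a Limit Shape]\label{Groups}
The conditions of Theorem~\ref{Criterion} fail on
\begin{itemize}
\item[(A)] every Cayley graph which carries a nonconstant bounded harmonic function, and
\item[(B)] the Cayley graph of the lamplighter group $(\Z/2\Z)\wr\Z$ described in Section~\ref{Lamp}, where in fact $|\partial D_n|\ge cn$ for some $c>0$ and all $n\ge2$.
\end{itemize}
\end{theo}

\noindent
Part (A) applies to the amenable group $(\Z/2\Z)\wr\Z^3$, while the graph in part (B) is amenable and has no nonconstant bounded harmonic functions \cite{KV}. So the displacement allowed in Theorem~\ref{Main} cannot be removed, even for such graphs.

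The proof of Theorem~\ref{Main} replaces Green's function estimates by a variance inequality. That inequality shows that a particle is unlikely to get past many vertices which each have a definite chance of remaining vacant. It follows that the mean density of IDLA nearly solves the obstacle problem, and a stability estimate for that problem converts this into a transport bound.

\section{Notation, Models, and Variance Estimates}\label{Setting}

Throughout, $G$ is an infinite connected simple graph with vertex set $V$ and degrees at most $d$. Our notation is as follows:
$$
\begin{array}{lll}
B(x,r) & \ & \{y\in V:\dist(x,y)\le r\}\\
\partial S & & \text{the vertices outside }S\text{ with a neighbor in }S\\
\one_S,\ |S| & & \text{the indicator function and the cardinality of }S\\
\alpha(S) & & \sum_{x\in S}\alpha(x)\\
\Delta f(x) & & \sum_{y\sim x}\big(f(y)-f(x)\big)\\
x_1,\dots,x_n & & \text{the starting points of the particles}\\
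\sigma & & \sum_i\delta_{x_i}\\
\rho(x) & & \Pp(x\in A)\\
u,\ \mu,\ D & & \text{the objects constructed in Lemma~\ref{Exist}}
\end{array}
$$
We call $f$ \emph{$R$-admissible} if it satisfies the constraints in \eqref{eq:norm}. Note that $\|\xi\|_R$ is nonincreasing in $R$, and that
\begin{equation}\label{eq:zeromass}
\|\xi\|_R\le\sum_x\xi_+(x)=\sum_x\xi_-(x)\qquad\text{whenever }\sum_x\xi(x)=0 .
\end{equation}

Let $X^1,\dots,X^n$ be independent simple random walks with $X^i_0=x_i$. For $I\subset\{1,\dots,n\}$ we build a set $A(I)$ by starting from the empty set, going through the $i\in I$ in increasing order, and adding the first vertex visited by $X^i$ which is not yet in the set. The IDLA cluster is $A=A(\{1,\dots,n\})$. We will use once the theorem of Diaconis and Fulton that the law of $A$ does not depend on the order of the particles \cite{DF}.

For rotor-router aggregation, each vertex is given a cyclic order of its neighbors and a pointer to one of them. The particles again move one at a time. A particle at a vacant vertex settles there, and a particle at an occupied vertex advances the pointer and follows it. A walk of this kind cannot remain in a finite set forever, so the process ends with a set $Q$ of $n$ occupied vertices.

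We now collect the probabilistic estimates that we need. The first is a standard coupling.

\begin{lem}[Removing a Particle]\label{Mono}
If $i\in I$, then $A(I)$ consists of $A(I\setminus\{i\})$ and one further vertex.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Mono}]
Just after particle $i$ is processed, the two sets have the form $S$ and $S\cup\{z\}$. If the next walk leaves $S$ at a vertex other than $z$, then both sets gain that vertex. If it leaves $S$ at $z$, then the smaller set gains $z$ and the larger one gains a new vertex. In both cases the relation persists.
\end{proof}

For $0\le p\le1$, let $I_p$ contain each index independently with probability $p$, independently of the walks.

\begin{theo}[Variance and Covering Estimates]\label{Key}
\
\begin{itemize}
\item[(A)] If $S_1,\dots,S_k$ are disjoint finite sets, then $\sum_j\Var|A\cap S_j|\le n$.
\item[(B)] If $0<\epsilon<1$ and $S$ is finite, then
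\[
\Pp\big(S\subset A(I_{1-\epsilon})\big)\cdot\sum_{x\in S}\big(1-\rho(x)\big)\le\frac1\epsilon .
\]
\end{itemize}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{Key}]
We use the Efron--Stein inequality in the following form \cite[Section 3.1]{BLM}: if $F$ is a square integrable function of independent variables, and $F_i$ is any square integrable function of all of them except the $i$th, then $\Var F\le\sum_i\E(F-F_i)^2$.

Let $F(I)=|S\cap A(I)|$, and take the $i$th variable to be the pair consisting of $X^i$ and the indicator of $i\in I_p$. By Lemma~\ref{Mono}, the difference $F(I_p)-F(I_p\setminus\{i\})$ is $0$ or $1$, so it equals its square. Hence
\begin{equation}\label{eq:var}
\Var F(I_p)\le\sum_i\E\big[F(I_p)-F(I_p\setminus\{i\})\big]=p\,\frac{d}{dp}\E F(I_p).
\end{equation}
The equality is the Margulis--Russo formula, which is obtained by differentiating the product measure. Now take $p=1$ and $S=S_j$, and sum the inequality over $j$. The removal of a particle affects at most one of the $S_j$, so (A) follows.

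For (B), let $m(p)=\E|S\setminus A(I_p)|$. This is a nonincreasing polynomial with $m(1)=\sum_S(1-\rho)$, and we may assume that $m(1)>0$. For $1-\epsilon\le p\le1$, Lemma~\ref{Mono}, Chebyshev's inequality, and \eqref{eq:var} give
\[
\Pp\big(S\subset A(I_{1-\epsilon})\big)\le\Pp\big(S\subset A(I_p)\big)\le\frac{\Var F(I_p)}{m(p)^2}\le\frac{-m'(p)}{m(p)^2}.
\]
The integral of the right side over $[1-\epsilon,1]$ is at most $1/m(1)$.
\end{proof}

\section{The Obstacle Problem on a Graph}\label{Obstacle}

\subsection{Existence and Mean Values}
We define the divisible sandpile by its obstacle problem. The equivalence with the dynamical description in the introduction is the least action principle of Levine and Peres \cite{LP1,LP3}. In that description, $u(x)$ is the mass which $x$ sends to each of its neighbors.

\begin{lem}[Least Solution]\label{Exist}
There is a least function $u\ge0$ with $\sigma+\Delta u\le1$, and it is finitely supported. Let $\mu:=\sigma+\Delta u$, $D:=\{u>0\}$, and $H:=\{\mu>0\}$. Then
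\begin{itemize}
\item[(A)] $0\le\mu\le1$, $\mu(V)=n$, and $\mu=1$ on $D\cup\{\sigma>0\}$;
\item[(B)] $H=\{\sigma>0\}\cup D\cup\partial D$, and $\mu(C)=\sigma(C)$ for every connected component $C$ of $H$;
\item[(C)] for every function $f$ on $V$,
\begin{equation}\label{eq:mv}
\sum_x\mu(x)f(x)=\sum_x\sigma(x)f(x)+\sum_xu(x)\Delta f(x).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Exist}]
Let $\sigma_j(x)=\sum_i\Pp(X^i_j=x)$. On an infinite connected graph of bounded degree the $j$-step transition probabilities tend to zero uniformly, so $\sigma_k\le1$ for some $k$. The finitely supported function $v=\sum_{j<k}\sigma_j/\deg$ satisfies $\sigma+\Delta v=\sigma_k\le1$.

The constraint can be written as $\deg(x)v(x)\ge\sigma(x)-1+\sum_{y\sim x}v(y)$. It therefore passes to the pointwise infimum $u$ of all nonnegative functions which satisfy it. If $u(x)>0$ and $\mu(x)<1$, then we could lower $u(x)$ slightly without violating the constraint, so $\mu=1$ on $D$. Off $D$ we have
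\begin{equation}\label{eq:offD}
\mu(x)=\sigma(x)+\sum_{y\sim x}u(y).
\end{equation}
Since $\sigma$ is integer valued and $\sum\Delta u=0$, this gives (A) and the description of $H$. The function $u$ vanishes at both ends of any edge leaving $H$, so $\sum_C\Delta u=0$, which completes (B). Part (C) is summation by parts.
\end{proof}

For a point source and harmonic $f$, Equation~\eqref{eq:mv} is a mean value property. Obtaining such identities by testing against the solution of an obstacle problem is the technique used for elliptic operators in \cite{C,BH} and for Riemannian manifolds in \cite{BBL}.

\subsection{Stability}
The pair $(u,\mu)$ has two properties: $\mu\le1$, and $\mu=1$ wherever $u>0$. Next we show that a pair $(v,\nu)$ has $\nu$ close to $\mu$ as soon as these hold approximately, with the second one required only where $v$ is large. The proof is a truncation argument in the manner of Kato's inequality.

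\begin{lem}[Stability in Transport Distance]\label{Stab}
Let $v\ge0$ be finitely supported and let $\nu=\sigma+\Delta v$. Then for all $K>0$ and $R\ge1$,
\[
\|\nu-\mu\|_R\le\sum_{\{v>K\}}(1-\nu)_+ +\sum_V(\nu-1)_+ +\frac dR\sum_V\min\{v,K\}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Stab}]
Let $w=v-u$, so that $\Delta w=\nu-\mu$. Write $w=g_1-g_2+g_3$, where
\[
g_1=(w-K)_+,\qquad g_2=(-w)_+,\qquad g_3=\min\{w_+,K\}.
\]
Where $g_1=0$ we have $\Delta g_1\ge0$. Where $g_1>0$ we have $v>K$ and $\Delta g_1\ge\Delta w\ge\nu-1$. By \eqref{eq:zeromass}, $\|\Delta g_1\|_R$ is at most the first sum.

Similarly, where $g_2=0$ we have $\Delta g_2\ge0$. Where $g_2>0$ we have $u>0$, so $\mu=1$ and $\Delta g_2\ge-\Delta w=1-\nu$. Hence $\|\Delta g_2\|_R$ is at most the second sum.

Finally, $0\le g_3\le\min\{v,K\}$, and an $R$-admissible $f$ has $|\Delta f|\le d/R$. Since $\sum f\Delta g_3=\sum g_3\Delta f$, the last term bounds $\|\Delta g_3\|_R$.
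\end{proof}

\section{The Universality Theorem}\label{Univ}

We divide the proof of Theorem~\ref{Main} into three lemmas. The first compares the mean density of IDLA with the sandpile, the second compares IDLA with its mean density, and the third treats the rotor-router model.

\begin{lem}[The Mean Density]\label{Mean}
For every $\delta>0$ there is an integer $R_0=R_0(d,\delta)$ such that $\|\rho-\mu\|_{R_0}\le\delta n$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Mean}]
Fix $0<\epsilon<1/2$. The constants $m,r,J,K$ below depend only on $d$ and $\epsilon$. Let
\[
Z=\{x:\rho(x)\le1-\epsilon\}.
\]
Since $\rho(V)=n$, we have $|V\setminus Z|\le2n$. Let $I=I_{1-\epsilon}$ and $m=\lceil\epsilon^{-3}\rceil$. By Theorem~\ref{Key}(B),
\begin{equation}\label{eq:cover}
\Pp\big(S\subset A(I)\big)\le\epsilon\qquad\text{for every finite }S\text{ with }|S\cap Z|\ge m .
\end{equation}

We first set aside the points at which $Z$ is sparse. Choose an integer $r>m$ with $2m/(r-m)\le\epsilon$, and let
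\[
Z_0=\{z\in Z:|Z\cap B(z,2r)|<m\},\qquad Z_1=Z\setminus Z_0 .
\]
A ball of radius $r$ has more than $r$ vertices, so for $z\in Z_0$ the ball $B(z,r)$ contains at least $r-m$ points of $V\setminus Z$. Any vertex lies in fewer than $m$ of these balls, because their centers are within distance $2r$ of each other. Therefore
\begin{equation}\label{eq:Z0}
|Z_0|\le\frac{m\,|V\setminus Z|}{r-m}\le\epsilon n .
\end{equation}

From each point of $Z_1$ there is a path of length at most $4rm$ which visits $m$ distinct points of $Z$, and a random walk follows this path with probability at least $d^{-4rm}$. Let $\theta_i$ be the time of the $J$th visit of $X^i$ to $Z_1$, counting repeated visits. It is almost surely finite since $V\setminus Z_1$ is finite. By the strong Markov property, applied at every $(4rm)$th visit, the probability that $X^i[0,\theta_i]$ contains fewer than $m$ points of $Z$ is at most
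\[
\big(1-d^{-4rm}\big)^{\lfloor(J-1)/(4rm)\rfloor}.
\]
We choose $J$ so that this is at most $\epsilon$.

For $i\in I$, let $\tau_i$ be the time at which $X^i$ settles in the construction of $A(I)$, and for $i\notin I$ let $\tau_i=0$. If $\tau_i>\theta_i$, then $X^i[0,\theta_i]$ is contained in $A(I\cap\{1,\dots,i-1\})$. The latter set is independent of $X^i$, and it is a subset of $A(I)$, so it also satisfies \eqref{eq:cover}. Conditioning on $X^i$, we obtain
\begin{equation}\label{eq:late}
\Pp(\tau_i>\theta_i)\le2\epsilon .
\end{equation}

Now stop the $i$th walk at time $\tau_i\wedge\theta_i$, and define
\[
\nu(x)=\sum_i\Pp\big(X^i_{\tau_i\wedge\theta_i}=x\big),\qquad
v(x)=\frac1{\deg(x)}\sum_i\E\,\big|\{t<\tau_i\wedge\theta_i:X^i_t=x\}\big| .
\]
A particle settles within distance $n$ of its starting point, so $v$ is finite and finitely supported. Given $I$ and the earlier walks, $\tau_i\wedge\theta_i$ is a stopping time for $X^i$. Counting expected arrivals and departures at each vertex therefore gives $\nu=\sigma+\Delta v$.

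The particles with $i\in I$ and $\tau_i\le\theta_i$ are stopped at distinct points of $A(I)\subset A$. By \eqref{eq:late}, the expected number of other particles is at most $3\epsilon n$. Since $\nu$ and $\rho$ both have mass $n$,
\begin{equation}\label{eq:nurho}
\sum_V(\rho-\nu)_+=\sum_V(\nu-\rho)_+\le3\epsilon n .
\end{equation}

It remains to bound the three sums in Lemma~\ref{Stab}, which we apply with $K=J/\epsilon$. By the definition of $\theta_i$ we have $v(Z_1)\le Jn$, so $v>K$ at no more than $\epsilon n$ points of $Z_1$. Using \eqref{eq:nurho} and \eqref{eq:Z0},
\[
\sum_{\{v>K\}}(1-\nu)_+\le3\epsilon n+\sum_{V\setminus Z}(1-\rho)+|Z_0|+\epsilon n\le7\epsilon n .
\]
Since $\rho\le1$, Equation~\eqref{eq:nurho} also gives $\sum(\nu-1)_+\le3\epsilon n$. Lastly,
\[
\sum_V\min\{v,K\}\le Jn+K|V\setminus Z_1|\le(2+2\epsilon)Kn\le3Kn .
\]
Adding the bound $\|\rho-\nu\|_R\le3\epsilon n$ from \eqref{eq:zeromass} and \eqref{eq:nurho}, we conclude that
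\[
\|\rho-\mu\|_R\le13\epsilon n+\frac{3dKn}{R}.
\]
The lemma follows by taking first $\epsilon$ small and then $R$ large.
\end{proof}

\begin{lem}[Fluctuations about the Mean]\label{Fluct}
For every $\delta>0$ there is a $b=b(d,\delta)$ such that $\E\|\one_A-\rho\|_R\le3\delta n+4bn/R$ for all $R\ge1$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Fluct}]
The plan is to cut the relevant part of the graph into cells of bounded diameter, and to show that the number of particles in a typical cell is nearly deterministic. Take $R_0$ from Lemma~\ref{Mean}, and set
\[
\ell=\lceil\delta^{-2}\rceil,\qquad L=\max\{\ell,R_0\},\qquad b=(2L+3)\ell .
\]
Let $W=\{x:\dist(x,H)\le L\}$. By Lemma~\ref{Exist}(B), each connected component $C$ of $W$ has $\mu(C)=\sigma(C)$. Call $C$ \emph{light} if $\sigma(C)<\ell$, and let $W_1$ be the union of the remaining components.

Suppose that $x\in C$ and $C\not\subset B(x,b)$. Then $C$ contains vertices at distance $j(2L+3)$ from $x$ for $0\le j<\ell$. By Lemma~\ref{Exist}, each of them is within distance $L+1$ of a vertex of $C$ at which $\mu=1$. These $\ell$ vertices are distinct and lie in $B(x,b)$, so $\mu(C\cap B(x,b))\ge\ell$. It follows that a light component lies within distance $b$ of any of its points, and that $\mu(B(x,b))\ge\ell$ for every $x\in W_1$.

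Choose a maximal set $N\subset W_1$ whose points are at mutual distance greater than $2b$. The balls of radius $b$ around them are disjoint, so $|N|\le n/\ell\le\delta^2n$. Partition $W_1$ into cells $S_x\subset B(x,2b)$, indexed by $x\in N$. By the Cauchy--Schwarz inequality and Theorem~\ref{Key}(A),
\begin{equation}\label{eq:heavy}
\sum_{x\in N}\E\big||A\cap S_x|-\rho(S_x)\big|\le\sqrt{|N|\,n}\le\delta n .
\end{equation}

We claim that almost surely $|A\cap C|\ge\mu(C)$ for every light component $C$. As the law of $A$ does not depend on the order of the particles, we may release the particles of $C$ first. There are fewer than $\ell\le L$ of them and they start in $H$. Each therefore stays within distance $L$ of its starting point until it settles, and so it settles in $C$. This proves the claim.

The function $f=(1-\dist(\cdot,H\cap W_1)/R_0)_+$, taken to be zero if $W_1$ is empty, is $R_0$-admissible. It vanishes off $W_1$ and equals $1$ on $H\cap W_1$. Lemma~\ref{Mean} thus gives $\rho(W_1)\ge\mu(W_1)-\delta n$, which is the same as
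\[
\sum_{C\text{ light}}\E\big[|A\cap C|-\mu(C)\big]+\E|A\setminus W|\le\delta n .
\]
By the claim, each random variable $Y$ on the left is nonnegative, and so $\E|Y-\E Y|\le2\E Y$. Hence
\begin{equation}\label{eq:light}
\sum_{C\text{ light}}\E\big||A\cap C|-\rho(C)\big|+\E|A\setminus W|+\rho(V\setminus W)\le2\delta n .
\end{equation}

Together, the sets $S_x$ and the light components partition $W$ into cells, each contained in a ball of radius $2b$. On each cell an $R$-admissible function is within $2b/R$ of a constant in $[0,1]$. Therefore
\[
\|\one_A-\rho\|_R\le\sum_{\text{cells }S}\big||A\cap S|-\rho(S)\big|+|A\setminus W|+\rho(V\setminus W)+\frac{2b}{R}\cdot2n .
\]
We finish by taking expectations and using \eqref{eq:heavy} and \eqref{eq:light}.
\end{proof}

For rotor-router aggregation we start from an observation of Levine and Peres \cite{LP1}: the net flow of particles differs from a gradient by a bounded amount on each edge.

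\begin{lem}[The Rotor-Router Estimate]\label{Rotor}
If $|f(x)-f(y)|\le1$ whenever $x\sim y$, then $\big|\sum f\,(\one_Q-\mu)\big|\le3dn$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Rotor}]
Let $N(x,y)$ be the total number of steps taken from $x$ to $y$, and let $v(x)=\sum_yN(x,y)/\deg(x)$. The cyclic rule gives $|N(x,y)-v(x)|\le1$ for $x\sim y$. Put $w=v-u$, and define an antisymmetric function on edges by
\[
\phi(x,y)=N(x,y)-N(y,x)-\big(u(x)-u(y)\big)=w(x)-w(y)+\kappa(x,y).
\]
Here $|\kappa|\le2$. Since $v$ vanishes off $Q$ and $|D|\le n$, the function $\kappa$ is supported on at most $dn$ edges and $\phi$ on at most $2dn$ edges. Conservation of mass gives $\sum_y\phi(x,y)=\mu(x)-\one_Q(x)$. Thus for any function $g$,
\begin{equation}\label{eq:flow}
\sum_Vg\,(\mu-\one_Q)=\sum_{\{x,y\}}\big(g(x)-g(y)\big)\phi(x,y),
\end{equation}
where the sum on the right is over unoriented edges.

If $w(x)>0$ then $x\in Q$, and if $w(x)<0$ then $\mu(x)=1$. So $w\,(\mu-\one_Q)\le0$ everywhere. Taking $g=w$ in \eqref{eq:flow} gives $\sum(\phi-\kappa)\phi\le0$, and hence $\|\phi\|_{\ell^2}\le\|\kappa\|_{\ell^2}\le2\sqrt{dn}$. It follows that $\|\phi\|_{\ell^1}\le\sqrt{2dn}\cdot2\sqrt{dn}\le3dn$. Now take $g=f$ in \eqref{eq:flow}.
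\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\delta=\epsilon/5$, and let $R$ be an integer with $R\ge\max\{R_0,4b/\delta\}$. Then (A) follows from Lemmas~\ref{Mean} and~\ref{Fluct}.

By Lemma~\ref{Mono}, changing one of the $n$ walks replaces at most one vertex of $A$ by another, and so it changes $\|\one_A-\mu\|_R$ by at most $1$. The bounded differences inequality \cite[Theorem 6.2]{BLM} says that such a function exceeds its mean by more than $t$ with probability at most $e^{-2t^2/n}$. This gives (B).

Part (C) is Lemma~\ref{Rotor} together with Kantorovich duality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Scaling}]
Fix $R$. Once $\delta_k\le1/R$, the function $f\circ\iota_k$ is $R$-admissible for every $1$-Lipschitz $f$ with values in $[0,1]$. The corollary now follows from parts (A) and (C) of Theorem~\ref{Main}.
\end{proof}

\begin{rmk}[The Exceptional Mass]
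Part (C) of Theorem~\ref{Main} has no analogue for IDLA. For a point source on $\Z$, the cluster is an interval whose center fluctuates on the scale $\sqrt n$ \cite{DF}. The average displacement is then unbounded, although only a vanishing fraction of the mass has to move at all.
\end{rmk}

\section{Results for a Single Source}\label{Single}

From now on $\sigma=n\delta_o$ with $n\ge2$, and we attach a subscript $n$ to the objects of Lemma~\ref{Exist}. By \eqref{eq:offD} we have $o\in D_n$, so
\begin{equation}\label{eq:size}
H_n=D_n\cup\partial D_n\qquad\text{and}\qquad|D_n|\le n\le|D_n|+|\partial D_n| .
\end{equation}
If $m\le n$, then $(m/n)u_n$ satisfies the constraint which defines $u_m$, and hence
\begin{equation}\label{eq:scale}
u_m\le\frac mn\,u_n .
\end{equation}
We will also use the elementary bound
\begin{equation}\label{eq:nbhd}
\big|\{x:0<\dist(x,S)\le R\}\big|\le d^R|\partial S| .
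\end{equation}

\subsection{The Criterion for a Limit Shape}
The additional fact that we need is that the mean density of IDLA cannot drop from nearly $1$ to nearly $0$ across an edge.

\begin{lem}[No Sharp Edges]\label{Edge}
Let $N$ be a Poisson variable of mean $n$, independent of the walks, and let $\tilde\rho(x)=\Pp(x\in A_N)$. If $x\sim y$, then
\[
\tilde\rho(y)\ge\frac1d\Big(\tilde\rho(x)-\frac1e\Big).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{Edge}]
Release the particles at the times of a Poisson process of rate one on $[0,n]$, with each walk taking no time. Let $M$ be the number of particles which visit $x$ up to and including the step at which they settle, so that $\tilde\rho(x)=\Pp(M\ge1)$. The second such particle finds $x$ occupied, and with probability at least $1/d$ it steps to $y$. In that case $y\in A_N$. Thus $\tilde\rho(y)\ge\Pp(M\ge2)/d$, and it suffices to show that $\Pp(M=1)\le1/e$.

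Using the same walks, run an auxiliary process in which every particle that reaches $x$ is discarded. Until a second particle reaches $x$, the two clusters agree away from $x$. So $M=1$ exactly when one particle is discarded. The auxiliary cluster is a Markov jump process. Discards do not change its state, and they occur at a rate which depends only on that state. Conditionally on its trajectory, the number of discards is therefore a Poisson variable, with some mean $\lambda$, and it equals one with probability $\lambda e^{-\lambda}\le1/e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Criterion}]
Let $\alpha,\beta:V\to[0,1]$ be finitely supported and let $S$ be finite and nonempty. Testing against $\min\{\dist(\cdot,S)/R,1\}$ and using \eqref{eq:nbhd} gives
\begin{equation}\label{eq:transfer}
\beta(V\setminus S)\le\alpha(V\setminus S)+\|\alpha-\beta\|_R+d^R|\partial S| .
\end{equation}

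Assume (B). Then $\|\mu_n-\one_{D_n}\|_{\ell^1}\le|\partial D_n|=o(n)$. Apply \eqref{eq:transfer} with $S=D_n$, $\alpha=\mu_n$, and $\beta=\one_{A_n}$. By Theorem~\ref{Main}(B) and the Borel--Cantelli lemma, $|A_n\setminus D_n|=o(n)$ almost surely. Since $|D_n|\le|A_n|$, the same holds for $|D_n\setminus A_n|$. The argument for $Q_n$ is identical, using Theorem~\ref{Main}(C). So (B) implies (C), and clearly (C) implies (A).

Now assume (A). Then $|S_n|=n+o(n)$ and $\E|A_n\triangle S_n|=o(n)$. In the notation of Lemma~\ref{Edge}, $\E|A_N\triangle A_n|=\E|N-n|\le\sqrt n$, so $\|\tilde\rho-\one_{S_n}\|_{\ell^1}=o(n)$. If $y\in\partial S_n$ and $x\in S_n$ is a neighbor of $y$, then the lemma shows that $\tilde\rho(x)\le1/2$ or $\tilde\rho(y)\ge1/(8d)$. Therefore
\[
|\partial S_n|\le10d\,\|\tilde\rho-\one_{S_n}\|_{\ell^1}=o(n).
\]
Next apply \eqref{eq:transfer} with $S=S_n$, $\alpha=\one_{A_n}$, and $\beta=\mu_n$, and take expectations. By Theorem~\ref{Main}(A) we get $\mu_n(V\setminus S_n)=o(n)$. Because $\mu_n\le1$ and $|S_n|=n+o(n)$, this means that
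\begin{equation}\label{eq:muS}
\|\mu_n-\one_{S_n}\|_{\ell^1}=o(n).
\end{equation}
In particular $|D_n\setminus S_n|=o(n)$.

To bound $|D_n|$ from below, fix $0<\epsilon<1$ and let $m=\lfloor(1-\epsilon)n\rfloor$. By \eqref{eq:offD} and \eqref{eq:scale}, we have $\mu_m\le(m/n)\mu_n\le1-\epsilon$ off $D_n$. So \eqref{eq:muS}, with $m$ in place of $n$, gives $|S_m\setminus D_n|=o(n)$, and hence $|D_n|\ge(1-\epsilon)n-o(n)$. As $\epsilon$ is arbitrary, $|D_n\triangle S_n|=o(n)$. Finally,
\[
|\partial D_n|\le|\partial S_n|+(d+1)|D_n\triangle S_n|=o(n),
\]
which is (B).
\end{proof}

\subsection{Bounded Harmonic Functions}
On a Cayley graph we can estimate the total mass emitted by the sandpile in two ways. The upper bound applies the mean value property to the boundary entropy of Furstenberg; see \cite{KV} for background.

\begin{proof}[Proof of Theorem~\ref{Groups}(A)]
Let $G$ be a Cayley graph of degree $d$ with identity $o$. Let $\omega_x$ be the law of the random walk from $x$, restricted to the shift-invariant events. Then $\omega_x=\frac1d\sum_{y\sim x}\omega_y$, so any two of these measures have bounded densities with respect to each other. By martingale convergence, every bounded harmonic function has the form $x\mapsto\int\varphi\,d\omega_x$. Our hypothesis and translation invariance therefore imply that
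\[
h:=\sum_{y\sim o}\KL(\omega_y\,\|\,\omega_o)>0,
\]
where $\KL(\alpha\|\beta)=\int\log(d\alpha/d\beta)\,d\alpha$. The function $F(x)=\KL(\omega_x\|\omega_o)$ satisfies $F(o)=0$ and
\[
\Delta F(x)=\sum_{y\sim x}\int\Big(\log\frac{d\omega_y}{d\omega_o}-\log\frac{d\omega_x}{d\omega_o}\Big)d\omega_y=\sum_{y\sim x}\KL(\omega_y\,\|\,\omega_x)=h .
\]
Applying \eqref{eq:mv} to the harmonic functions $x\mapsto\omega_x(E)$ gives $\sum_x\mu_n(x)\omega_x=n\omega_o$. Hence $F\le\log(n/\mu_n)$ on $H_n$. Applying \eqref{eq:mv} to $F$, we get
\[
h\,u_n(V)=\sum_V\mu_nF\le n\log n+|\partial D_n|\le n(\log n+d).
\]
So $t(n):=u_n(V)/n$ is $O(\log n)$.

Suppose now that $|\partial D_n|=o(n)$, and fix an integer $R\ge1$. By \eqref{eq:scale} the function $v=u_{2n}-2u_n$ is nonnegative, and $\Delta v=\mu_{2n}-2\mu_n$. Let $f=\min\{\dist(\cdot,H_n),R\}$. Then $|\Delta f|\le d$. By \eqref{eq:size} and \eqref{eq:nbhd}, $f=R$ outside a set of at most $n+d^R|\partial D_n|$ vertices, which is at most $3n/2$ for large $n$. For such $n$,
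\[
d\,v(V)\ge\sum_Vv\,\Delta f=\sum_Vf\mu_{2n}\ge\frac{Rn}{2},
\]
and so $t(2n)-t(n)\ge R/(4d)$. Since $R$ is arbitrary, $t(2^j)/j\to\infty$, which is a contradiction.
\end{proof}

\subsection{The Lamplighter Graph}\label{Lamp}
Put a lamp on every edge of $\Z$. A vertex of the lamplighter graph consists of a finite set of lit lamps and a position $y\in\Z$. Its four neighbors are obtained by moving to $y\pm1$ and leaving the lamp on the edge just crossed either on or off. This is the Cayley graph of $(\Z/2\Z)\wr\Z$ which is also known as the Diestel--Leader graph $\mathrm{DL}(2,2)$. The source $o$ has $y=0$ and no lit lamps.

\begin{proof}[Proof of Theorem~\ref{Groups}(B)]
Say that a vertex has \emph{type} $(a,b,y)$ if its position is $y$ and $[a,b]$ is the smallest interval containing $0$, $y$, and all lit edges. Call it \emph{$k$-deep} if $a+k\le y\le b-k$. We will show that few vertices of $D_n$ are deep, whereas a set with small boundary must contain many deep vertices.

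A random step to the right changes the type $(a,b,y)$ to $(a,\max\{b,y+1\},y+1)$, with one exception: if $y=a<0$, then with probability $1/2$ the entry $a$ becomes $a+1$. Steps to the left behave symmetrically. So the transition operator $P$ of the walk preserves the functions which depend only on type. The function $U=4u_n$ is the increasing limit of the iterates of $g\mapsto(Pg+n\delta_o-1)_+$ started from zero, and $o$ is the only vertex of type $(0,0,0)$. Hence $U=U(a,b,y)$ depends only on type. Moreover,
\begin{equation}\label{eq:PU}
PU\le U+1\ \text{ everywhere},\qquad PU=U+1\ \text{ on }D_n\setminus\{o\}.
\end{equation}

If $a<y<b$ and $U(a,b,y)>0$, then \eqref{eq:PU} says that the second difference of $U(a,b,\cdot)$ at $y$ equals $2$. In one of the two directions the successive increments are then at least $1,3,5,\dots$, all the way to the end of $[a,b]$. Therefore
\begin{equation}\label{eq:ends}
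U(a,b,b)\ge(b-y)^2\qquad\text{or}\qquad U(a,b,a)\ge(y-a)^2 .
\end{equation}
Fix $k\ge2$. By reflection symmetry, at least half of the $k$-deep vertices of $D_n$ satisfy the first inequality. For a given pair $(a,b)$, such vertices exist only if $a<b$ and $T:=U(a,b,b)\ge k^2$, and there are at most $2^{b-a}\sqrt T$ of them. Assign to such a pair the index $j\ge0$ determined by
\[
2(7/2)^j\le T<7(7/2)^j .
\]

We claim that all vertices of type $(a,b+j,b+j)$ belong to $D_n$. Let $t_i=U(a,b+i,b+i)$ for $i\ge0$, and let $s_i=U(a,b+i,b+i-1)$ for $i\ge1$. The transition rule and \eqref{eq:PU} give
\[
t_i+1\ge\tfrac14t_{i-1}+\tfrac14s_i\qquad\text{and}\qquad s_i+1\ge\tfrac12t_i\qquad(i\ge1).
\]
Eliminating $s_i$ yields $t_i+2\ge\frac27(t_{i-1}+2)$. Hence $t_j+2\ge(2/7)^j(T+2)>2$, which proves the claim.

There are at least $2^{b-a+j-1}$ vertices of type $(a,b+j,b+j)$, because only the leftmost lamp can be prescribed. For fixed $j$, different pairs give different types. Since $|D_n|\le n$, the sum of $2^{b-a}$ over all pairs of index $j$ is at most $2^{1-j}n$. The number of $k$-deep vertices of $D_n$ is thus at most
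\[
2\sum_j\sqrt7\,(7/2)^{j/2}\,2^{1-j}n=4\sqrt7\,n\sum_j(7/8)^{j/2},
\]
where the sums run over those $j$ with $7(7/2)^j>k^2$. We fix $k$, independently of $n$, so large that this is at most $n/8$.

Finally, divide the vertices into classes of four. Two vertices are in the same class if they have the same position $y$ and their lamps agree except possibly on the edges $[y-k,y-k+1]$ and $[y+k-1,y+k]$. Each class has diameter at most $4k$, and the member with both of these lamps lit is $k$-deep. So the classes contained in $D_n$ cover at most $n/2$ vertices, and every other vertex of $D_n$ is within distance $4k$ of $\partial D_n$. By \eqref{eq:size},
\[
n\le|D_n|+|\partial D_n|\le\frac n2+\big(5^{4k}+1\big)|\partial D_n| ,
\]
and so $|\partial D_n|\ge cn$ with $c>0$ independent of $n$.
\end{proof}

\end{document}
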